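\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\fP}{\mathfrak P}
\newcommand{\bP}{\overline{\mathfrak P}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\bw}{\boldsymbol\omega}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
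\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\dv}{div}

\title{Vanishing of Brauer classes on arbitrary K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Brauer class on a K3 surface over a number field becomes geometrically trivial modulo infinitely many primes, and we bound their number from below. This removes the hypotheses from a theorem of Maulik and Tayou. After a finite extension of the ground field that depends only on the surface, the class vanishes over the residue fields themselves. An example over $\Q$ shows that this extension cannot be avoided.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a number field $K\subset\C$, a K3 surface $X$ over $K$ and a class $\alpha\in\Br(X)$. At all but finitely many primes $\fP$ of $K$, the surface has good reduction $X_\fP$ and the class is unramified. Such a prime gives a class $\alpha_\fP\in\Br(X_\fP)$, and a class $\alpha_{\bP}\in\Br(X_{\bP})$ over an algebraic closure of the residue field. We study the two sets
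\[
\cS(X,\alpha)=\{\fP\mid\alpha_\fP=0\}\ \subset\ \overline\cS(X,\alpha)=\{\fP\mid\alpha_{\bP}=0\}.
\]
Write $|\fP|$ for the norm of $\fP$. Let $T$ be the transcendental lattice of $X(\C)$, let $t$ be its rank, and put $\theta=2/\max(t-2,2)$. Since $t\le 21$, we have $\theta\ge 2/19$.

\begin{theorem}\label{main}
For every $X$ and every $\alpha$, the set $\overline\cS(X,\alpha)$ is infinite. More precisely, for every $\epsilon>0$ and all large $Y$,
\[
\#\{\fP\in\overline\cS(X,\alpha)\mid |\fP|\le Y\}\ \ge\ (\log Y)^{\theta-\epsilon}.
\]
\end{theorem}

The next result concerns the residue fields themselves. Recall that $X$ has complex multiplication if the Hodge endomorphism field of $T_\Q$ has degree $t$.

\begin{theorem}\label{arith}
The conclusion of Theorem \ref{main} holds for $\cS(X,\alpha)$ in each of the following cases.
\begin{enumerate}
\item For some $N\ge3$, the order of $\alpha$ is prime to the order of the image of $\Gal(\overline K/K)$ in $\mathrm{Aut}\,H^2(X_{\overline K},\mu_N)$.
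\item The order of $\alpha$ has no prime factor $\le19$.
\item $X$ has complex multiplication, and either $\alpha$ has odd order or $K$ is not totally real.
\end{enumerate}
In particular, there is a finite extension $K_1/K$, depending only on $X$, such that $\cS(X_{K'},\alpha')$ is infinite for every finite extension $K'/K_1$ and every $\alpha'\in\Br(X_{K'})$.
\end{theorem}

Some hypothesis is necessary here.

\begin{theorem}\label{counter}
Let $X$ be the elliptic K3 surface over $\Q$ given by
\[
y^2=x^3-10s^4x+s^5(s^2+8).
\]
There is a class $\alpha\in\Br(X)$ of order $2$ with the following property. Let $p$ be an odd prime at which $X$ has good reduction and $\alpha$ is unramified. Then $\alpha_p\ne0$, although $\alpha_{\overline p}=0$ whenever $p\equiv7\pmod 8$.
\end{theorem}

\subsection{Prior work and applications}
Frei, Hassett and V\'arilly-Alvarado \cite[Theorem 1.1]{FHVA} showed that $\cS(X,\alpha)$ contains a set of positive density if the endomorphism field of $T_\Q$ is totally real and $T_\Q$ has odd dimension over it. This covers all odd $t$. They asked whether $\cS(X,\alpha)$ is infinite in the remaining cases. By Theorem \ref{counter} the answer is negative in general, and by Theorem \ref{main} the geometric form of the question has a positive answer.

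The closest earlier result is due to Maulik and Tayou \cite[Theorem 1.1]{MT}. They assume that $t\ne2,4$ and that the geometric order of $\alpha$ is prime to the discriminant of $T$ and to the primes of bad reduction. Their theorem is stated for $\cS(X,\alpha)$. Its proof enlarges $K$, produces infinitely many primes with $\alpha_{\bP}=0$, and then deduces $\alpha_\fP=0$ from a lemma of \cite[\S4]{FHVA}, where the primes are chosen to split completely in an auxiliary field. Theorem \ref{counter} shows that this deduction is not valid for arbitrary primes, although our example lies outside the hypotheses of \cite{MT}. We therefore read their theorem as a statement about $\overline\cS(X,\alpha)$, or equivalently about $\cS(X,\alpha)$ after a finite extension. Theorems \ref{main} and \ref{arith} prove this statement with no hypothesis and make it quantitative.

One case remains open. If $X$ has no complex multiplication and neither Theorem \ref{arith} nor \cite{FHVA} applies, we do not know whether $\cS(X,\alpha)$ is infinite over $K$ itself. This includes some pairs covered by the literal statement in \cite{MT}. The difficulty is that we have no control over Frobenius at the primes we produce.

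A geometrically nonzero class can vanish only where the Picard rank jumps. Such primes were shown to be infinite in number in \cite{Cha18,ST,SSTT,Tay}, in increasing generality. For Kummer surfaces of products of elliptic curves, David, Fu and Wang \cite{DFW} obtained the count $(\log\log Y)^\eta$ for every $\eta<1/2$. Theorem \ref{main} gives $(\log Y)^{\theta-\epsilon}$ for every K3 surface. It also gives the geometric form of \cite[Corollary 1.2]{MT} without its coprimality hypothesis.

\begin{corollary}\label{section}
Let $X\to\mathbb P^1$ be a genus one fibration on a K3 surface over $K$. Then $X_{\bP}\to\mathbb P^1$ has a section for infinitely many $\fP$.
\end{corollary}

\subsection{Strategy of the proof}
As in \cite{MT}, the primes we want are those where a point $x$ of a GSpin Shimura variety with level structure meets certain special divisors $\cZ(m,\beta)$. Following Charles \cite{Cha18}, we show that the height of $x$ with respect to these divisors is more than a few places can account for. Earlier proofs obtain this height from an exact formula. That requires good integral models and compactifications at the bad primes, which is the source of the coprimality hypotheses in \cite{MT}.

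We use no model at the bad primes. At those places we measure proximity to a divisor by Jensen's formula on a small polydisc. The resulting height is independent of the point, up to an error of the size of the degree of the divisor. This comparison needs only the divisor of a Borcherds product \cite{HM}, and not its normalization. We may then replace $x$ by a CM point, where an elementary count of special endomorphisms, in the tradition of Gross and Zagier \cite{GZ}, gives both an upper and a lower bound.

The upper bound serves as a Liouville inequality at $x$. As in \cite{ST,SSTT}, it forces certain local lattices to have no short vectors, and this bounds the contribution of each place. Summing over all $m$, rather than over a square class, makes these bounds simple and uniform. At places of bad reduction the local lattices come from the deformation theory of $1$-motives.

\subsection{Organization of the paper}
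In \S2 we reduce Theorems \ref{main} and \ref{arith} to a statement on special endomorphisms. In \S3 we define the heights, state the main estimates and deduce that statement. The comparison of heights is proved in \S4, the local estimates in \S\S5 and 6, and the estimates at CM points in \S7. Theorem \ref{counter} is proved in \S8.

\section{K3 surfaces and Brauer classes: reductions}

In this section we freely discard finitely many primes.

\subsection{Background results}
Let $H=H^2(X(\C),\Z(1))$, with the quadratic form $Q$ equal to $-\frac12$ times the self-intersection. Then $T\subset H$ is an even lattice of signature $(t-2,2)$. A choice of place of $\overline K$ above $\fP\nmid\ell$ identifies $H_\ell=H\otimes\Z_\ell$ with $H^2(X_{\bP},\Z_\ell(1))$. By the Tate conjecture in odd characteristic \cite{Mau,Cha13,Mad15}, $\Pic(X_{\bP})\otimes\Z_\ell$ consists of the classes in $H_\ell$ that are fixed by a power of Frobenius.

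Suppose that $r\alpha=0$. Lift $\alpha$ to $H^2(X,\mu_r)$, and let $a\in H/rH$ be the image of this lift. The Kummer sequence gives
\begin{equation}\label{kummer}
\alpha_{\bP}=0\iff a\in\Pic(X_{\bP})/r .
\end{equation}
In particular $\alpha_{\bP}=0$ if $X_{\bP}$ has Picard rank $22$. Note also that it suffices to prove Theorem \ref{main} over a finite extension of $K$.

\subsection{Descent to the residue field}
Let $d_\fP$ be the order of Frobenius on $\Pic(X_{\bP})$.

\begin{lemma}\label{descent}
The kernel of $\Br(X_\fP)\to\Br(X_{\bP})$ is killed by $d_\fP$. The prime factors of $d_\fP$ are at most $19$. If $N\ge3$ is prime to $\fP$, then $d_\fP$ divides the order of Frobenius on $H^2(X_{\bP},\mu_N)$.
\end{lemma}

\begin{proof}
By the Hochschild--Serre spectral sequence, the kernel embeds in $H^1(\F_\fP,\Pic(X_{\bP}))$. As $\Pic(X_{\bP})$ is torsion free, this group equals $H^1(\Z/d_\fP,\Pic(X_{\bP}))$. Frobenius fixes an ample class, whose orthogonal complement has rank at most $21$. So a prime $\ell\mid d_\fP$ satisfies $\ell-1\le21$. Finally, $\Pic(X_{\bP})/N$ embeds in $H^2(X_{\bP},\mu_N)$, and a lattice automorphism of finite order that is trivial modulo $N$ is trivial.
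\end{proof}

\begin{lemma}\label{cmk3}
If $X$ has complex multiplication, there is a set of rational primes $p$ of positive density such that every $\fP\mid p$ satisfies $|\fP|\le p^2$, $\operatorname{rank}\Pic(X_{\bP})=22$ and $d_\fP\le2$. If $K$ is not totally real, then $d_\fP=1$ for some $\fP$ above each such $p$.
\end{lemma}

\begin{proof}
Embed the CM field $E$ in $\C$ by its action on $H^{2,0}$. Let $K'$ be a Galois number field containing $K$, $E$ and the field cut out by $H^2(X_{\overline K},\mu_3)$. Take the primes $p$ whose Frobenius class in $\Gal(K'/\Q)$ is that of complex conjugation. The primes above $p$ in the maximal totally real subfield of $E$ do not split in $E$. By a theorem of Ito \cite[Theorem 1.1]{Ito}, this implies that the reductions have Picard rank $22$. The decomposition groups in $\Gal(K'/K)$ have order at most $2$. If $K$ is not totally real, some conjugate of complex conjugation acts nontrivially on $K$, and the corresponding decomposition group is trivial. Apply Lemma \ref{descent} with $N=3$.
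\end{proof}

\subsection{Special endomorphisms}
Let $L$ be an even lattice of signature $(n,2)$ and let $N\ge2$. In \S\ref{models} we recall the Shimura variety $M$ of level $N$ attached to $L$, its Kuga--Satake abelian scheme $A$, and the lattices $V(A_S)$ of special endomorphisms. Each special endomorphism has a class in $L/NL$. We shall prove the following.

\begin{theorem}\label{special}
Let $n\ge2$ and let $\beta\in L/NL$ be nonzero. Let $x=[z,1]\in M(K)$ be a point with $L\cap z^\perp=0$. Assume that the rational primes lying below a prime $\fP$ with $\operatorname{rank}V(A_{x,\bP})=n+2$ have density zero. Then for every $\epsilon>0$ and all large $Y$, there are at least $(\log Y)^{2/n-\epsilon}$ primes $\fP$ with $|\fP|\le Y$ such that $V(A_{x,\bP})$ has an element of class $\beta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
If $t=2$, then $X$ has complex multiplication and Lemma \ref{cmk3} applies. If $t=3$, then \cite[Theorem 1.1]{FHVA} applies. Assume $t\ge4$.

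Fix a prime $\ell_0$. Let $\Pi$ be the set of rational primes lying below a prime $\fP$ whose Frobenius has finite order on $T_{\ell_0}$. At such $\fP$ the Picard rank is $22$, and $d_\fP$ is bounded. Hence, for a fixed sufficiently divisible $e$, we have $p\in\Pi$ if and only if $\mathrm{Frob}_p^e$ acts trivially on one of the $[K:\Q]$ summands of $\mathrm{Ind}_K^\Q T_{\ell_0}$. This condition defines a closed analytic subset of the image of $\Gal(\overline\Q/\Q)$, which is an $\ell_0$-adic Lie group. The subset is stable under conjugation and its boundary has measure zero. So $\Pi$ has a density by Chebotarev's theorem \cite[I.2.2]{Ser}. If this density is positive, then $\overline\cS(X,\alpha)$ contains $\gg Y^{1/[K:\Q]}/\log Y$ primes of norm at most $Y$, and we are done. Assume that it is zero.

Lift $a$ to $H$ and write the lift as $a_0+a_1$, with $a_0\in\NS(X_\C)^\vee$ and $a_1\in T^\vee$. Put
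\[
d=|T^\vee/T|,\qquad L=T,\qquad N=dr,\qquad \beta=da_1\bmod NL.
\]
If $\beta=0$, then $a\in\NS(X_\C)/r$ and there is nothing to prove. Otherwise, consider the point $x=[z,1]$ of $M$ defined by the Hodge structure on $T$. After a finite extension of $K$, it is $K$-rational and the identifications $T_\ell=\V_{\ell,x}$ are Galois equivariant \cite{Del,And,Mad15}. We have $L\cap z^\perp=0$. If $V(A_{x,\bP})$ has rank $t$, then it spans $T_{\ell_0}\otimes\Q$, so $\fP$ lies above $\Pi$. Thus Theorem \ref{special} applies with $n=t-2$.

Let $\varphi\in V(A_{x,\bP})$ have class $\beta$, and let $\ell\mid r$. The realization $\varphi_\ell\in T_\ell$ is fixed by a power of Frobenius, and $\varphi_\ell/d\in a_1+rT_\ell$. So $a_0+\varphi_\ell/d$ lies in $H_\ell$, is congruent to $a$ modulo $r$, and is fixed by a power of Frobenius. It therefore lies in $\Pic(X_{\bP})\otimes\Z_\ell$. By \eqref{kummer}, $\alpha_{\bP}=0$.
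\end{proof}

\begin{proof}[Proof of Theorem \ref{arith}]
In cases (1) and (2), Lemma \ref{descent} shows that $\cS(X,\alpha)$ and $\overline\cS(X,\alpha)$ differ by a finite set. Case (3) follows from Lemmas \ref{descent} and \ref{cmk3}. For $K_1$, take the field cut out by $H^2(X_{\overline K},\mu_3)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{section}]
The fibre class $f$ is primitive in $H$, so some $a\in H$ has intersection number $1$ with $f$. Let $r$ be the intersection number of $f$ with an ample class. Over a finite extension of $K$, the class of $a$ modulo $r$ comes from $H^2(X,\mu_r)$. By Theorem \ref{main} and \eqref{kummer}, for infinitely many $\fP$ there is a line bundle on $X_{\bP}$ of fibre degree $1$ modulo $r$. Twisting by a power of the ample class makes the fibre degree $1$. The Riemann--Roch theorem on the generic fibre gives a section.
\end{proof}

\section{GSpin Shimura varieties and heights}

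\subsection{Integral models and special divisors}\label{models}
Our references are \cite{Mad16}, \cite[\S4]{AGHM} and \cite[\S6]{HM}. Write $(\,\cdot\,)$ for the bilinear form of $(L,Q)$. Put $V=L_\Q$ and $G=\mathrm{GSpin}(V)$, and let $\mathcal D$ be the space of oriented negative planes in $V_\R$. Let $\Omega$ be the set of primes dividing $2N\det L$. Choose a sufficiently small, neat, compact open subgroup of $G(\mathbb A_f)\cap C(N\widehat L)^\times$ that equals $G(\Z_p)$ at every $p\notin\Omega$. Here $C$ denotes the Clifford algebra. This subgroup acts trivially on $L/NL$. The associated Shimura variety $M$ has a smooth quasi-projective model $\cM$ over $\Z[\Omega^{-1}]$.

The lattice $C(L)$ defines a polarized abelian scheme $A\to\cM$, with a $\Z/2$-grading and a right action of $C(L)$. Let $\HH_\bullet$ denote its $\ell$-adic, de Rham or crystalline realization. Left multiplication by $L$ gives saturated submodules $\V_\bullet\subset\End(\HH_\bullet)$. The bundle $\V_\dR$ is self-dual of rank $n+2$ and stable under the connection. It has a filtration $\bw=\Fil^1\subset\Fil^0=(\Fil^1)^\perp$, where $\Fil^0$ consists of the elements that preserve the Hodge filtration of $\HH_\dR$. The Kodaira--Spencer map identifies the tangent bundle with $\Hom(\Fil^1,\Fil^0/\Fil^1)$.

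For a connected $\cM$-scheme $S$, an endomorphism of $A_S$ is \emph{special} if its realizations lie in $\V_\bullet$. Over a field of characteristic zero it suffices to check the de Rham realization. Special endomorphisms are self-adjoint. They form a lattice $V(A_S)$ of rank at most $n+2$, with a positive definite form given by $\varphi\circ\varphi=Q(\varphi)$. The realization maps are isometric, and $\varphi_\dR\in\Fil^0$. The realizations at the primes $\ell\mid N$ assign to $\varphi$ a \emph{class} in $L/NL$. At a complex point $[z,g]$, the lattice of special endomorphisms is $V\cap g\widehat L\cap z^\perp$.

For $m\ge1$ and $\mu\in L/NL$, let $\cZ(m,\mu)$ classify the special endomorphisms of norm $m$ and class $\mu$. It is finite and unramified over $\cM$, is smooth in characteristic zero, and defines an effective Cartier divisor on $\cM$. This is the divisor attached in \cite{HM} to the lattice $NL$ and the coset $\mu$; see also \cite[\S3.2]{MT}. Put $\cZ(m)=\sum_\mu\cZ(m,\mu)$. Since $\cZ(m,0)=\cZ(m/N^2)$, we have
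\begin{equation}\label{primitive}
\cZ(m)=\sum_{N^{2j}\mid m}\ \sum_{\mu\ne0}\cZ(m/N^{2j},\mu).
\end{equation}

\subsection{Auxiliary CM points}\label{cmpoints}
From now on $x$ is as in Theorem \ref{special}. It lies on none of the divisors $\cZ(m)$.

Let $\mu\in L/NL$ be nonzero. There is $u_\mu\in L^\vee$ with $(u_\mu\cdot\mu)\not\equiv0\pmod N$. Adding a large multiple of a negative vector of $NL$, we arrange that $Q(u_\mu)<0$. Choose a rational negative plane $V_\mu$ containing $u_\mu$, and orient it so that it lies in the component of $\mathcal D$ containing $z$. The point $y_\mu=[V_\mu,1]$ is a CM point on the same geometric component of $M$ as $x$. Its lattice of special endomorphisms is
\[
W_\mu=L\cap V_\mu^\perp,
\]
which has rank $n$. Pairing with $u_\mu$ shows that no element of $W_\mu$ has class $\mu$. So $y_\mu$ lies on none of the divisors $\cZ(m,\mu)$.

We enlarge $K$ so that all the $y_\mu$ are rational. This does not affect Theorem \ref{special}. Let $\Sigma$ be a finite set of places of $K$ containing the archimedean places, the places ramified over $\Q$, those above $\Omega$ or dividing some $\det W_\mu$, and those at which $x$ or some $y_\mu$ fails to extend to $\cM$.

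\subsection{Heights}
Let $y$ be $x$ or one of the $y_\mu$, and let $v\in\Sigma$. We choose a small closed polydisc $U=U_{y,v}$ with centre $y$, and a generator $\omega_U$ of $\bw$ near $U$. The polydisc lies in $M(\C)$ if $v$ is archimedean, and otherwise in the rigid space of $M$ over a finite extension of $K_v$. The choice is made precise in \S5, \S\ref{bad} and \S\ref{cmupper}.

Let $g$ be a nonzero meromorphic function near $U$. Let $\fm_U(g)$ be the mean value of $\log|g|$ on $U$ if $v$ is archimedean, and the logarithm of the Gauss norm of $g$ otherwise. Then $\fm_U(gg')=\fm_U(g)+\fm_U(g')$. If $g$ is holomorphic, then $\fm_U(g)\ge\log|g(y)|_v$, with equality if $g$ has no zero on $U$. So for a divisor $\cZ$ not containing $y$, with equation $g$ near $U$, the number
\[
\nu_v(y,\cZ)=\fm_U(g)-\log|g(y)|_v
\]
is well defined. With $n_v=[K_v:\Q_v]$, we put
\[
h_\cZ(y)=\sum_{\fP\notin\Sigma}(y\cdot\cZ)_\fP\log|\fP|+\sum_{v\in\Sigma}n_v\,\nu_v(y,\cZ),
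\]
where $(y\cdot\cZ)_\fP$ is the intersection multiplicity on $\cM$. Every term is additive in $\cZ$, and is nonnegative if $\cZ$ is effective. We write $h_{m,\mu}$ for $h_{\cZ(m,\mu)}$.

\subsection{Main estimates}
Implied constants may depend on the choices made so far and on $\epsilon$, but not on $m$, $B$ or $\fP$. Put $w(m)=\sum_{d\mid m}d^{n/2}$. Then $w(m)\ll m^{n/2+\epsilon}$ and $\sum_{m\le B}w(m)\ll B^{n/2+1}$.

\begin{proposition}\label{global}
For $\mu\ne0$, we have $h_{m,\mu}(x)=h_{m,\mu}(y_\mu)+O(w(m))$.
\end{proposition}

\begin{proposition}\label{cm}
For $\mu\ne0$ and large $B$, we have
\[
h_{m,\mu}(y_\mu)\ll m^{n/2+\epsilon}\qquad\text{and}\qquad\sum_{m\le B}h_{m,\mu}(y_\mu)\gg B^{n/2+1}\log B.
\]
\end{proposition}

Together with \eqref{primitive}, these two propositions give the Liouville inequality
\begin{equation}\label{liouville}
h_{\cZ(m)}(x)\ll m^{n/2+\epsilon}.
\end{equation}
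It is used to prove the next two estimates, and plays no role in the proofs of the first two.

\begin{proposition}\label{fixed}
For $v\in\Sigma$, we have $\sum_{m\le B}\nu_v(x,\cZ(m))\ll B^{n/2+1}$.
\end{proposition}

\begin{proposition}\label{good}
For $\fP\notin\Sigma$ above $p$, we have
\[
\sum_{m\le B}(x\cdot\cZ(m))_\fP\log|\fP|\ll B^{\frac n2+\epsilon}+B^{\frac{n+1}2}\frac{\log p}{\sqrt p}+B^{\frac n2+1}\frac{\log p}{p}.
\]
The last term can be omitted unless $V(A_{x,\bP})$ has rank $n+2$ and $p\ll B^{n/2+1}$.
\end{proposition}

\subsection{Proof of Theorem \ref{special}}
Let $\mathcal P_B$ be the set of primes $\fP\notin\Sigma$ such that $V(A_{x,\bP})$ has an element of class $\beta$ and norm at most $B$. By \eqref{liouville}, these primes satisfy $\log|\fP|\ll B^{n/2+\epsilon}$. It therefore suffices to show that $\#\mathcal P_B>B^{1-\epsilon}$ for every $\epsilon>0$ and all large $B$.

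Propositions \ref{global} and \ref{cm} give
\begin{equation}\label{lower}
\sum_{m\le B}h_{m,\beta}(x)\gg B^{n/2+1}\log B.
\end{equation}
Only the places in $\Sigma\cup\mathcal P_B$ contribute to this sum, and $\cZ(m,\beta)\le\cZ(m)$. By Proposition \ref{fixed}, the places in $\Sigma$ contribute $O(B^{n/2+1})$.

Suppose that $\#\mathcal P_B\le B^{1-\epsilon}$, and sum Proposition \ref{good} over $\mathcal P_B$. The first terms add up to $O(B^{n/2+1})$. So do the second terms, because
\[
\sum_{\fP\in\mathcal P_B}\frac{\log p}{\sqrt p}\ll B^{(1-\epsilon)/2}\log B.
\]
The third terms occur only for $p\ll B^{n/2+1}$ in a set of density zero. By partial summation they add up to $o(B^{n/2+1}\log B)$. For large $B$ this contradicts \eqref{lower}.\qed

\section{Global estimate}

We prove Proposition \ref{global}. Write $y=y_\mu$. Let $M^*$ be the Baily--Borel compactification of the geometric component of $M$ containing $x$ and $y$. It is a normal projective variety over $K$, and $\bw$ extends to an ample line bundle on it.

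\subsection{Comparison of two polydiscs}
For a nonzero rational section $s$ of $\bw^k$ on $M^*$, put $\fm_U(s)=\fm_U(s/\omega_U^k)$ and
\[
\delta(s)=\sum_{v\in\Sigma}n_v\bigl(\fm_{U_{x,v}}(s)-\fm_{U_{y,v}}(s)\bigr).
\]
Then $\delta(ss')=\delta(s)+\delta(s')$. The next lemma is a standard compactness property. At finite places it is a form of Izumi's inequality, cf.\ \cite{BFJ}.

\begin{lemma}\label{izumi}
For nonzero $s\in H^0(M^*,\bw^k)$, we have $\delta(s)=O(k)$.
\end{lemma}

\begin{proof}
We may assume $k\ge1$, and we treat each $v$ separately. Suppose that $v$ is archimedean. Fix a smooth metric on the pullback of $\bw$ to a resolution of $M^*$. The functions $k^{-1}\log\|s\|$ are quasi-plurisubharmonic with respect to a fixed form. Normalized to have supremum $0$, such functions form a bounded set in $L^1$ \cite{GuZe}. Hence $\fm_U(s)=\sup\log\|s\|+O(k)$ for both polydiscs.

Suppose that $v$ is finite. The two Gauss norms define divisorial valuations of the function field. So they correspond to components of the special fibre of some normal projective model. After a finite extension, de Jong's theorem \cite[Theorem 6.5]{dJ} gives an alteration $\mathcal Y$ of this model that is regular and projective, with geometrically connected generic fibre. Extend $\bw$ to $\mathcal Y$ and choose an ample class $\mathcal H$. Let $\sum_ib_iY_i$ be the special fibre, and write
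\[
\dv(s)=D+\sum_i\tau_ib_iY_i
\]
with $D$ horizontal and effective. Up to $O(k)$ and a common constant factor, each of the two numbers $\fm_U(s)$ is one of the $\tau_i$. So it suffices to show that $\tau_i-\tau_j=O(k)$.

Intersecting with $Y_j\cdot\mathcal H^{n-1}$ gives
\[
\sum_{i\ne j}(\tau_i-\tau_j)\,b_i\,(Y_i\cdot Y_j\cdot\mathcal H^{n-1})\le k\,(\bw\cdot Y_j\cdot\mathcal H^{n-1}).
\]
The intersection numbers on the left are nonnegative, and are positive when $Y_i$ meets $Y_j$. Let $\tau=\min_i\tau_i$. The inequality shows that if $\tau_j-\tau=O(k)$, then $\tau_i-\tau=O(k)$ for every $Y_i$ that meets $Y_j$. Since the special fibre is connected, the lemma follows.
\end{proof}

\subsection{A Borcherds product}
Let $\rho$ be the Weil representation of $NL$. Let $a(m',\mu')$ denote the Fourier coefficient functionals on the space $M_{1+n/2}(\rho)$ of holomorphic modular forms. Choose finitely many indices $(m_i,\mu_i)$, with $m_i\ge0$ and $\mu_i\in(NL)^\vee/NL$, whose functionals form a basis of the dual space. By \cite{McG}, there are rational numbers $c_i=c_i(m,\mu)$ with
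\[
a(m,\mu)+\sum_ic_i\,a(m_i,\mu_i)=0.
\]
The standard bounds for the coefficients of a form of weight at least $2$ give $c_i=O(w(m))$.

By Borcherds' criterion \cite[Theorem 3.1]{Bor99}, there is a weakly holomorphic form $f$ of weight $1-n/2$ for $\overline\rho$ whose terms of nonpositive degree are
\[
q^{-m}(\mathfrak e_\mu+\mathfrak e_{-\mu})+\sum_ic_i\,q^{-m_i}(\mathfrak e_{\mu_i}+\mathfrak e_{-\mu_i}).
\]
Its coefficients $c(m',\mu')$ are rational with bounded denominators, again by \cite{McG}. Now apply \cite[Theorem A]{HM} to the lattice $NL$. For a sufficiently divisible positive integer $e$, the Borcherds product \cite{Bor98} of $ef$ is a rational section $\psi$ of $\bw^k$ on $\cM$, where $k=e\,c(0,0)=O(e\,w(m))$, and
\[
\dv(\psi)=2e\Bigl(\cZ(m,\mu)+\sum_{m_i>0}c_i\,\cZ(m_i,\mu_i)\Bigr).
\]
The integer $e$ may depend on $m$; it will cancel.

The boundary of $M^*$ has codimension at least $2$, unless $n=2$ and $V$ is split. In that case Kudla's product formula \cite[Theorem 2.1]{Kud} gives the order of $\psi$ along a boundary divisor. It is a fixed multiple of
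\[
e\sum_{m'\in\Z_{\ge0}}\sum_{\mu'}c(-m',\mu')\,\sigma_1(m'),
\]
where $\mu'$ runs over a fixed finite family of cosets and $\sigma_1(0)=-1/24$. This is $O(e\,w(m))$.

Fix a nonzero section $s_0$ of a power of $\bw$ on $M^*$ that vanishes on the $\cZ(m_i,\mu_i)$ and on the boundary divisors. Then $\psi s_0^j$ is regular on $M^*$ for some $j=O(e\,w(m))$. Lemma \ref{izumi} gives
\begin{equation}\label{deltapsi}
\delta(\psi)=O(e\,w(m)).
\end{equation}

\subsection{Proof of Proposition \ref{global}}
For $m_i>0$, fix a rational function $g_i$ on $\cM$ such that $\cZ_i=\cZ(m_i,\mu_i)-\dv(g_i)$ contains neither $x$ nor $y$. The section $s=\psi\prod_ig_i^{-2ec_i}$ has divisor $2e(\cZ(m,\mu)+\sum_ic_i\cZ_i)$, so it has a nonzero finite value at $x$ and at $y$. Apply the product formula to $s(x)$, written in a fixed basis of the fibre of $\bw$ at $x$. This gives
\[
h_{\dv(s)}(x)=\sum_{v\in\Sigma}n_v\,\fm_{U_{x,v}}(s)+O(|k|),
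\]
and the same holds at $y$. Subtracting and using \eqref{deltapsi}, we obtain
\[
h_{\dv(s)}(x)-h_{\dv(s)}(y)=\delta(s)+O(|k|)=O(e\,w(m)).
\]
The fixed divisors $\cZ_i$ contribute $O(e\,w(m))$ to the left side. Dividing by $2e$ proves the proposition.\qed

\section{Archimedean estimates}

\subsection{A counting lemma}
The following lemma is used at every place of $\Sigma$.

\begin{lemma}\label{count}
Let $\Lambda$ be a Euclidean lattice of rank at most $n+2$. Let $f$ be an injective additive map from $\Lambda$ to a valued field, such that $-\log|f(\lambda)|\le C\|\lambda\|^{n+1}$ for all $\lambda\ne0$ and some constant $C$. Then for $R\ge1$,
\[
\sum_{0<\|\lambda\|\le R}\log^+\frac1{|f(\lambda)|}\ll R^{n+2}.
\]
\end{lemma}

\begin{proof}
For $s\ge0$, consider the set of $\lambda$ with $|f(\lambda)|\le e^{-s}$. It contains $0$. The hypothesis, applied to differences, shows that its points are at mutual distance $\gg(1+s)^{1/(n+1)}$. So it has $\ll R^{n+2}(1+s)^{-(n+2)/(n+1)}$ nonzero points of length at most $R$. Integrate over $s\ge0$.
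\end{proof}

\subsection{Local equations}
Let $v$ be archimedean, and let $y$ be $x$ or one of the $y_\mu$. Write the corresponding complex point as $[z',g]$ and put $\Lambda=V\cap g\widehat L$. Take $U$ small enough to lift to $\mathcal D$. Then $\omega_U$ is a holomorphic map to $V_\C$. Put $f_\lambda=(\lambda\cdot\omega_U)$. Near $U$ we have
\begin{equation}\label{equations}
\cZ(m)=\sum_{\lambda\in\Lambda,\ Q(\lambda)=m}\dv(f_\lambda).
\end{equation}
When $f_\lambda(y)\ne0$, write $\nu(\lambda)=\nu_v(y,\dv f_\lambda)$.

Fix a Euclidean norm on $V_\R$. If $f_\lambda$ has no zero on $U$, then $\nu(\lambda)=0$. If it has one, then $\|\lambda\|^2\asymp Q(\lambda)$. By compactness of the unit sphere, $\fm_U(f_\lambda)=\log\|\lambda\|+O(1)$. Hence
\begin{equation}\label{nuarch}
\nu(\lambda)=\log\frac{\|\lambda\|}{|f_\lambda(y)|}+O(1).
\end{equation}

\subsection{Proof of Proposition \ref{fixed} for archimedean $v$}
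Take $y=x$, and let $\lambda\in\Lambda$ be nonzero. If $Q(\lambda)>0$, then \eqref{liouville} gives $\nu(\lambda)\ll Q(\lambda)^{(n+1)/2}$. If $Q(\lambda)\le0$, then $|f_\lambda(x)|\gg\|\lambda\|$. By \eqref{nuarch}, Lemma \ref{count} applies to $\lambda\mapsto f_\lambda(x)$.

Only vectors with $\|\lambda\|\le R$ contribute to the sum over $m\le B$, for some $R\asymp\sqrt B$. For these,
\[
\nu(\lambda)\le O(1)+\log^+\frac R{\max(1,|f_\lambda(x)|)}+\log^+\frac1{|f_\lambda(x)|}.
\]
The first and third terms add up to $O(R^{n+2})$. The map $\lambda\mapsto f_\lambda(x)$ is a surjection $V_\R\to\C$. So for $1\le\xi\le R$, there are $O(R^n\xi^2)$ vectors with $\|\lambda\|\le R$ and $|f_\lambda(x)|\le\xi$. The second terms therefore add up to $\ll\int_1^RR^n\xi\,d\xi\ll R^{n+2}$.\qed

\section{Non-archimedean estimates}

\subsection{Primes outside $\Sigma$}
Let $\fP\notin\Sigma$ lie above $p$, and let $y$ be $x$ or one of the $y_\mu$. The completed maximal unramified extension of $\cO_{K,\fP}$ is $\breve\Z_p=W(\overline\F_p)$. For $j\ge1$, let $\Lambda_j$ be the lattice of special endomorphisms of $A_y$ over $\breve\Z_p/p^j$. These lattices decrease with $j$, and $\Lambda_1=V(A_{y,\bP})$. If $y$ is not on $\cZ(m,\mu)$, the moduli interpretation gives, as in \cite[Lemma 7.2]{SSTT},
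\begin{equation}\label{multiplicity}
(y\cdot\cZ(m,\mu))_\fP=\sum_{j\ge1}\#\{\varphi\in\Lambda_j\mid Q(\varphi)=m,\ \varphi\text{ has class }\mu\}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{good}]
Take $y=x$. Let $a_1\le a_2\le\cdots$ be the successive minima of $\Lambda_j$ for the length $\sqrt Q$. By the geometry of numbers,
\begin{equation}\label{minima}
\#\{\varphi\in\Lambda_j\mid0<Q(\varphi)\le B\}\ll\sum_{i:\ a_i\le\sqrt B}\frac{B^{i/2}}{a_1\cdots a_i},
\end{equation}
with a constant depending only on $n$. We must multiply this by $\log|\fP|$ and sum over $j$.

Apply \eqref{multiplicity} and \eqref{liouville} with $m=a_1^2$. This gives $j\log|\fP|\ll(a_1^2)^{n/2+\epsilon}$. So only those $j$ with $j\log|\fP|\ll B^{n/2+\epsilon}$ occur. The terms of \eqref{minima} with $i\le n$ are at most $(B/a_1^2)^{n/2}$. With $\eta=n/(n+2\epsilon)<1$, they contribute
\[
\ll B^{n/2}\log|\fP|\sum_j(j\log|\fP|)^{-\eta}\ll B^{n/2}\bigl(B^{n/2+\epsilon}\bigr)^{1-\eta}=B^{n/2+\epsilon}.
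\]

Now let $i>n$, and take independent vectors of $\Lambda_j$ of lengths $a_1,\dots,a_i$. Their de Rham realizations over $\breve\Z_p/p^j$ lie in $\Fil^0$. On $\Fil^0$ the bilinear form factors through $\Fil^0/\Fil^1$, which is free of rank $n$. So their Gram matrix is congruent modulo $p^j$ to a matrix over $\breve\Z_p$ of rank at most $n$. Its determinant is therefore a positive integer divisible by $p^{j(i-n)}$. Hadamard's inequality gives
\[
a_1\cdots a_i\gg p^{j(i-n)/2}.
\]
Summing over $j$ for $i=n+1$ and $i=n+2$ gives the other two terms of the proposition. The case $i=n+2$ occurs only if $\Lambda_1$ has rank $n+2$ and $p\ll B^{n/2+1}$.
\end{proof}

\subsection{Local equations at primes in $\Sigma$}\label{bad}
Let $v\in\Sigma$ lie above $p$. We make no assumption on the reduction of $A_y$, or on $L$ and the level at $p$. In the case of good reduction, the next proposition is the kind of description used by Maulik and Poonen \cite{MP}.

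\begin{proposition}\label{disc}
Let $y\in M(K)$, and fix local analytic coordinates at $y$. Over a suitable finite extension $F$ of $K_v$, there are arbitrarily small polydiscs $U$ with centre $y$ that have the following property. There is a finitely generated group $\Lambda$ of horizontal sections of $\V_\dR$ over $U$, on which $Q$ is integral and positive definite. For every $y'\in U(\overline F)$, the de Rham realization identifies $V(A_{y'})$ with
\[
\{\lambda\in\Lambda\mid f_\lambda(y')=0\},\qquad\text{where }f_\lambda=(\lambda\cdot\omega_U).
\]
\end{proposition}

\begin{proof}
We enlarge $F$ and shrink $U$ as needed. Let $R\simeq\cO_F\langle t_1,\dots,t_n\rangle$ be the ring of analytic functions on $U$ that are bounded by $1$.

\emph{Step 1: uniformization.} The abelian scheme $(A\times A^\vee)^4$ is principally polarized. For small $U$, it has a level structure prime to $p$, and its classifying map sends $U$ into one residue disc of a toroidal compactification of the Siegel moduli space \cite[Chapter IV]{FC}. So the direct factor $A$ extends to a semi-abelian scheme over $R$ with constant special fibre.

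The theory of degenerations \cite[Chapter III]{FC}, \cite[\S1]{Mad19} now provides an extension $\mathsf G$ of an abelian scheme $\mathsf B$ by a split torus $\mathsf T$ over $R$, a lattice $\mathsf Y$, and a homomorphism $u:\mathsf Y\to\mathsf G(R[1/p])$. At each $y'$, the $1$-motive $[u_{y'}:\mathsf Y\to\mathsf G_{y'}]$ is the Raynaud uniformization of $A_{y'}$, and it has the same endomorphisms as $A_{y'}$. The de Rham realization of $[u]$, with its filtration and connection, is $\HH_\dR$. The polarization of $A$ induces a polarization of $\mathsf B$, a positive definite form on $\mathsf Y$, and an embedding of finite index of $\mathsf Y$ in the character group of $\mathsf T$.

\emph{Step 2: removing the monodromy.} We follow Raynaud \cite[\S4.5]{Ray}. Fix a uniformizer $\pi$ of $F$. There is a unique homomorphism $u_2:\mathsf Y\to X_*(\mathsf T)\otimes\pi^\Z\subset\mathsf T(F)$ such that $u_1=u-u_2$ is integral at $y$. After shrinking $U$, the map $u_1$ takes values in $\mathsf G(R)$, and the $1$-motive $\mathsf M=[u_1:\mathsf Y\to\mathsf G]$ over $R$ is constant modulo $p^2$.

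An endomorphism of $[u_{y'}]$ commutes with the valuation of $u_{y'}$, hence with $u_2$. So $\End(A_{y'})$ is the ring of endomorphisms of $\mathsf M_{y'}$ that commute with $u_2$. The de Rham realization of $[u_2:\mathsf Y\to\mathsf T]$ splits canonically by its Hodge filtration, and this splitting is horizontal because $u_2$ is constant. Taking Baer sums, we identify $\HH_\dR$ with the de Rham realization of $\mathsf M$ over $R[1/p]$. This respects the filtrations, the connections and the above endomorphisms.

\emph{Step 3: deformation theory.} Let $\mathcal E$ be the ring of endomorphisms of $\mathsf M_y$ over $\cO_{\overline F}/p^2$ that commute with $u_2$. Let $\mathsf B_0$ be the geometric special fibre of $\mathsf B$. By rigidity, $\mathcal E$ embeds in $\End(\mathsf Y)\times\End(\mathsf B_0)\times\End(\mathsf T)$. So it is finitely generated, and we may assume that its elements are defined over $\cO_F/p^2$. They are then endomorphisms of $\mathsf M$ over $R/p^2$.

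The de Rham realization of $\mathsf M$ is the value on $R$ of the Dieudonn\'e crystal of its $p$-divisible group \cite{ABV}. So each $\varphi\in\mathcal E$ defines a horizontal endomorphism $\varphi_\dR$ of $\HH_\dR$. By the Serre--Tate theorem for $1$-motives \cite{BM}, $\varphi$ lifts to $\mathsf M_{y'}$ if and only if the induced endomorphism of the $p$-divisible group does. The divided powers on $(p^2)$ are topologically nilpotent, also for $p=2$. By Grothendieck--Messing theory \cite{Mes}, the lift therefore exists if and only if $\varphi_\dR$ preserves the Hodge filtration at $y'$. Thus $\End(A_{y'})$ is the subring of $\mathcal E$ defined by this condition.

\emph{Step 4: the lattice.} Let $\Lambda\subset\mathcal E$ be the group generated by all the $V(A_{y'})$. For $\varphi\in\Lambda$, the section $\varphi_\dR$ lies in the horizontal subbundle $\V_\dR$. Hence $\varphi_\dR^2$ is the scalar $Q(\varphi_\dR)$. Now $\varphi$ acts on the graded pieces of the weight filtration of $\HH_\dR$ through its action on $\mathsf Y$, $\mathsf B_0$ and $\mathsf T$. Comparing characteristic polynomials shows that $Q(\varphi_\dR)$ is an integer, and it equals $\varphi^2$ in $\End(\mathsf Y)\times\End(\mathsf B_0)$.

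Special endomorphisms are self-adjoint. So $\varphi$ is self-adjoint on $\mathsf Y$ and on $\mathsf B_0$, and its action on $\mathsf T$ is determined by its action on $\mathsf Y$. By positivity of the two involutions, $Q(\varphi_\dR)>0$ unless $\varphi=0$. We may thus regard $\Lambda$ as a positive definite lattice of horizontal sections. Finally, $f_\lambda(y')=0$ means that $\lambda\in\Fil^0$ at $y'$. By Step 3, this holds exactly when $\lambda$ is an endomorphism of $A_{y'}$, which is then special.
\end{proof}

We take the polydiscs $U_{y,v}$ from this proposition, small enough that $\V_\dR$ has a horizontal basis. Since $Q$ is nondegenerate on $\Lambda$, the rank of $\Lambda$ is at most $n+2$.

Formula \eqref{equations} holds on $U$. Indeed, if $\lambda\ne0$ and $f_\lambda(y')=0$, then $\lambda\notin\Fil^1$ because $Q(\lambda)\ne0$. So $f_\lambda$ vanishes to order one at $y'$, by Kodaira--Spencer. Both sides of \eqref{equations} then have the same multiplicity at every $y'$, namely the number of elements of norm $m$ in $V(A_{y'})$.

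By Kodaira--Spencer again, $\lambda\mapsto f_\lambda$ is injective on the $F$-vector space of horizontal sections. So the Gauss norm $\|f_\lambda\|$ is a norm on this space. It is bounded on $\Lambda$, and for nonzero $\lambda\in\Lambda$ we have $Q(\lambda)^{-1}\le|Q(\lambda)|_v\ll\|f_\lambda\|^2$. With $\nu(\lambda)=\nu_v(y,\dv f_\lambda)$ as before, this gives
\begin{equation}\label{nufinite}
-\log Q(\lambda)-O(1)\le\nu(\lambda)+\log|f_\lambda(y)|_v\le O(1).
\end{equation}

\subsection{Proof of Proposition \ref{fixed} for finite $v$}
Take $y=x$. By \eqref{liouville}, we have $\nu(\lambda)\ll Q(\lambda)^{(n+1)/2}$. By the left inequality in \eqref{nufinite}, Lemma \ref{count} applies to $\lambda\mapsto f_\lambda(x)$ with $\|\lambda\|=\sqrt{Q(\lambda)}$. By the right inequality,
\[
\sum_{m\le B}\nu_v(x,\cZ(m))\le\sum_{0<Q(\lambda)\le B}\Bigl(O(1)+\log^+\frac1{|f_\lambda(x)|_v}\Bigr)\ll B^{n/2+1}.\qed
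\]

\section{Estimates at CM points}

We prove Proposition \ref{cm}. Fix $\mu\ne0$, and write $y=y_\mu$, $W=W_\mu$ and $\Delta=\det W$.

\subsection{The upper bound}\label{cmupper}
We need one elementary fact. A definite integral lattice of rank at most $2$ represents an integer $b\ne0$ in $O(|b|^\epsilon)$ ways, uniformly in the lattice. To see this in rank $2$, view the lattice inside an imaginary quadratic field, with $Q$ equal to $c$ times the norm. If $\lambda_0$ represents $b$, then $\lambda\mapsto c\lambda\overline{\lambda_0}$ embeds the set of representations in the set of algebraic integers of norm $b^2$. The number of these is at most six times the number of divisors of $b^2$.

Let $\Lambda$ be the lattice attached to $y$ at a place $v\in\Sigma$, or the lattice $\Lambda_1$ at a prime $\fP\notin\Sigma$. It contains $W$ as a saturated sublattice, and the orthogonal complement of $W$ is definite of rank at most $2$. Write $\lambda\in\Lambda$ as $\lambda'+\lambda''$, with $\lambda'\in W^\vee$ and $\lambda''\perp W$. Then $\Delta\lambda''\in\Lambda$.

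Consider the vectors $\lambda\notin W$ with $Q(\lambda)=m$. At archimedean places we keep only those with $\|\lambda\|^2\ll m$, as the others do not contribute. There are $O(m^{n/2})$ choices for $\lambda'$. Each choice determines the integer
\[
b=Q(\Delta\lambda'')=\Delta^2\bigl(m-Q(\lambda')\bigr),\qquad0<|b|\ll m,
\]
and leaves $O(m^\epsilon)$ choices for $\lambda''$.

\emph{Primes $\fP\notin\Sigma$.} A vector of class $\mu$ does not lie in $W$. Suppose that it lies in $\Lambda_j$. Since $p\nmid\Delta$, the orthogonal complement of $W$ in $\V_\dR$ is self-dual of rank $2$, and it meets $\Fil^0$ in the isotropic line $\Fil^1$. The realization of $\Delta\lambda''$ over $\breve\Z_p/p^j$ lies on this line, so $p^j\mid b$. For fixed $\lambda'$, the sum of $\log|\fP|$ over the pairs $(\fP,j)$ with $p^j\mid b$ is at most $[K:\Q]\log|b|$. By \eqref{multiplicity}, all these primes together contribute $O(m^{n/2+\epsilon})$.

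\emph{Places $v\in\Sigma$.} By Kodaira--Spencer, the functions $f_\lambda$ for $\lambda$ in a basis of $W$ are local coordinates at $y$. We choose $U_{y,v}$ to be a polydisc in these coordinates. For nonzero $\lambda\in W$, the divisor of $f_\lambda$ is then a hyperplane through $y$, so it is not a component of $\cZ(m,\mu)$. By \eqref{equations}, $\nu_v(y,\cZ(m,\mu))$ is at most the sum of $\nu(\lambda)$ over the vectors $\lambda\notin W$ of norm $m$.

The vector $\omega_U(y)$ is isotropic and lies in the plane $W^\perp\subset\V_{\dR,y}$. Let $\omega'$ be the isotropic vector of this plane with $(\omega_U(y)\cdot\omega')=1$. Then
\[
b/\Delta^2=Q(\lambda'')=f_\lambda(y)\,(\lambda''\cdot\omega').
\]
If $v$ is archimedean, then $|b|\ge1$ and the last factor is $O(\sqrt m)$. If $v$ is finite, then $|b|_v\gg1/m$ and the last factor is bounded. In both cases $|f_\lambda(y)|_v\gg1/m$. So $\nu(\lambda)\ll\log2m$ by \eqref{nuarch} and \eqref{nufinite}. Hence $v$ contributes $O(m^{n/2+\epsilon})$, and the upper bound is proved.

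\subsection{The lower bound}
Let $\mathbf k$ be the even Clifford algebra of $V_\mu$, which is an imaginary quadratic field. The following lemma is well known, cf.\ \cite{AGHM17}; we include a proof.

\begin{lemma}\label{supersingular}
Let $\fP\notin\Sigma$ lie above a prime $p$ that is inert in $\mathbf k$. Then $\Lambda_1=V(A_{y,\bP})$ has rank $n+2$. Moreover $\Lambda_1\otimes\Z_\ell=\V_{\ell,y}$ for all $\ell\ne p$, and $\det\Lambda_1\le p^2|\det L|$.
\end{lemma}

\begin{proof}
The complex structure on $C(V)_\R$ at $y$ is left multiplication by an element of $\mathbf k_\R$. So $A_y$ is geometrically isogenous to a power of an elliptic curve with complex multiplication by $\mathbf k$, and $A_{y,\bP}$ is supersingular. Therefore $\End(A_{y,\bP})\otimes\Z_\ell=\End(\HH_\ell)$ for $\ell\ne p$. Likewise $\End(A_{y,\bP})\otimes\Z_p$ is the part of $\End(\HH_\crys)$ fixed by $\Phi$, the conjugation by Frobenius.

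Let $\mathcal V$ be the group of endomorphisms of $A_{y,\bP}$ that are odd for the grading, commute with the right action of $C(L)$, and anticommute with $W$. In $\End(C(V))$, the first two conditions define the left multiplications by odd elements. Expanding in an orthogonal basis shows that the third then cuts out $V_\mu$. By the comparison isomorphisms, the same linear conditions cut out the orthogonal complement of $W$ in $\V_\ell$ and in $\V_\crys$. So $\mathcal V$ has rank $2$ and consists of special endomorphisms. It follows that $\Lambda_1$ has rank $n+2$. Since $\Lambda_1$ is saturated in $\End(A_{y,\bP})$, we get $\Lambda_1\otimes\Z_\ell=\V_{\ell,y}$.

As $p\nmid\Delta$, it remains to show that $p^3\nmid\det\mathcal V$. Let $\mathcal N$ be the orthogonal complement of $W$ in $\V_\crys$, so that $\mathcal V\otimes\Z_p=\mathcal N^{\Phi=1}$. It is a hyperbolic plane over $\breve\Z_p$, with an isotropic basis $e_1,e_2$. The map $\Phi$ is a semilinear isometry of $\mathcal N[1/p]$ of slope zero, and $p\Phi(\mathcal N)\subset\mathcal N$. If $\Phi$ preserves the two isotropic lines, then it preserves $\mathcal N$. If it exchanges them, then $\Phi e_1=ce_2$ and $\Phi e_2=c^{-1}e_1$, where $c$ has valuation $0$ or $\pm1$. In each case one of the lattices $\langle e_1,e_2\rangle$, $\langle e_1,pe_2\rangle$, $\langle pe_1,e_2\rangle$ is stable under $\Phi$. That lattice is spanned by its fixed vectors, and its determinant divides $p^2$.
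\end{proof}

Let $\fP$ be as in the lemma. Every class in $L/NL$ occurs in $\Lambda_1$, so the vectors of class $\mu$ form a coset of $N\Lambda_1$. The successive minima of $\Lambda_1$ are at least $1$, and their product is $O(p)$. Hence $N\Lambda_1$ has a fundamental domain of volume $O(p)$ and diameter $O(p)$. For large $B$ and $p\le B^{1/4}$, the coset therefore contains $\gg B^{n/2+1}/p$ vectors of norm at most $B$. All the terms of the height are nonnegative, so \eqref{multiplicity} gives
\[
\sum_{m\le B}h_{m,\mu}(y)\gg B^{n/2+1}\sum_p\frac{\log p}p\gg B^{n/2+1}\log B.
\]
Here $p$ runs over the primes $p\le B^{1/4}$ that are inert in $\mathbf k$ and lie below no place of $\Sigma$. This proves Proposition \ref{cm}.\qed

\section{A class that never vanishes}

We prove Theorem \ref{counter}. Consider the elliptic curves
\[
E:\ y^2=x^3-x,\qquad E':\ y^2=u^3+4u^2+2u.
\]
They have complex multiplication by $\Z[i]$ and by $\Z[\sqrt{-2}]$, and good reduction at all odd primes. The surface $X$ is the one attached to this pair by Inose \cite{Ino}. We first determine its cohomology over $\Q$.

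\begin{lemma}\label{inose}
There is an isomorphism of $\Gal(\overline\Q/\Q)$-modules
\[
H^2(X_{\overline\Q},\Z_2(1))\simeq\bigl(\NS(X_{\overline\Q})\otimes\Z_2\bigr)\oplus\Hom(T_2E,T_2E').
\]
\end{lemma}

\begin{proof}
The Kummer surface $X'$ of $E\times E'$ is birational to the pencil of cubics $s(x^3-x)=u^3+4u^2+2u$, where $s=\tau^2$ and $\tau$ is the parameter. Substituting $u=\xi x$ turns the cubic into
\[
\zeta^2=2\xi^4-s\xi^3+2s\xi+s^2.
\]
This quartic has the rational point $(0,s)$. Its classical invariants are $I=30s^2$ and $J=-27s^2(s^2+8)$. So it is birational over $\Q(s)$ to $y^2=x^3-10s^2x+s^2(s^2+8)$. The generic fibre of $X$ is the quadratic twist of this curve by $s$. Since $s=\tau^2$, we obtain a rational map $X'\dashrightarrow X$ of degree $2$ defined over $\Q$.

The curves $E$ and $E'$ are not isogenous. So the transcendental lattice of $E\times E'$ is $H^1(E)\otimes H^1(E')$, which is unimodular of rank $4$. That of $X'$ is the same lattice with its form multiplied by $2$. It follows that $X$ has Picard rank $18$. Its fibres at $s=0$ and $s=\infty$ have type $\mathrm{II}^*$, and with the zero section they span a unimodular lattice of rank $18$. Hence $\NS(X_{\overline\Q})$ and $T$ are unimodular, and $H$ is their direct sum.

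Pullback embeds $T$ in the transcendental lattice of $X'$ and multiplies the form by $2$. Comparing discriminants, we see that it is bijective. All these maps come from correspondences defined over $\Q$, so they are Galois equivariant on $2$-adic cohomology.
\end{proof}

Let $\phi:E[2]\to E'[2]$ be the homomorphism whose kernel and image are both generated by the point $(0,0)$. It is Galois equivariant. By Lemma \ref{inose}, it defines an invariant class in $H^2(X_{\overline\Q},\mu_2)$. We have $H^1(X_{\overline\Q},\mu_2)=0$ and $X(\Q)\ne\emptyset$, so this class lifts to $H^2(X,\mu_2)$ by the Hochschild--Serre spectral sequence. Let $\alpha\in\Br(X)[2]$ be the image of a lift.

Let $p$ be as in the theorem, and suppose that $\alpha_p=0$. Then $\phi$ is the reduction modulo $2$ of the second component of a class in $\Pic(X_p)$. This component is a homomorphism $\widetilde\phi:T_2E\to T_2E'$ that intertwines the Frobenius endomorphisms $\pi$ and $\pi'$ of the two curves at $p$. In particular, $\pi$ and $\pi'$ have a common eigenvalue.

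By Deuring's theorem, $\pi$ generates $\Q(i)$ if $p\equiv1\pmod4$, and $\pi^2=-p$ otherwise. Likewise, $\pi'$ generates $\Q(\sqrt{-2})$ if $p\equiv1,3\pmod8$, and $\pi'^2=-p$ otherwise. A common eigenvalue therefore forces $p\equiv7\pmod8$.

In that case $-p=\gamma^2$ with $\gamma\in\Z_2^\times$. Both curves have all their $2$-torsion rational over $\F_p$, because $2$ is a square modulo $p$. So $(\pi-1)/2$ acts on $T_2E$, with eigenvalues $(\pm\gamma-1)/2$ that differ by a unit. Hence $T_2E=T^+\oplus T^-$, where $\pi$ acts on $T^\pm$ by $\pm\gamma$. The same holds for $E'$, and $\widetilde\phi$ respects these decompositions. Since $\phi$ has rank one, its kernel is $T^+/2$ or $T^-/2$.

Now the automorphism $i$ of $E$ anticommutes with $\pi$, because $p\equiv3\pmod4$. It therefore exchanges $T^+/2$ and $T^-/2$. But it fixes $(0,0)$, which generates the kernel of $\phi$. This contradiction shows that $\alpha_p\ne0$.

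Finally, if $p\equiv7\pmod8$, then the square of Frobenius acts trivially on $\Hom(T_2E,T_2E')$. So $X_{\overline p}$ has Picard rank $22$, and $\alpha_{\overline p}=0$ by \eqref{kummer}.\qed

\end{document}
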